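# Gaussian free field fluctuations of the five-vertex model at every slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the five-vertex model with any corner weight $r>1$ and any non-extremal slope. We prove that its ergodic Gibbs measure is unique, that the height variance is logarithmic with an explicit coefficient, and that the height function converges to a Gaussian free field. The main step is an exact coupling: the interacting five-vertex height function is a level surface in the space-time history of domino shuffling.

## 1. Introduction

Put $\mathbf 1=e_1+e_2$. A *height function* is a map $h:\mathbb Z^2\to\mathbb Z$ with $h(x+e)-h(x)\in\{0,1\}$ for $e\in\{e_1,e_2,\mathbf 1\}$. Its level lines are vertex-disjoint monotone paths, and the five-vertex model gives weight $r$ to each of their corners. Boundary values fix the total length of the paths, so an equivalent weight is
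$$\prod_x r^{-|h(x+e_1)-h(x+e_2)|}.\tag{1}$$
Gibbs measures live on height functions modulo constants. The non-extremal slopes are $u=(s,t)$ with $s,t>0$ and $s+t<1$.

### Previous results

Height functions of vertex models in a liquid phase are expected to converge to the Gaussian free field (GFF). The best results I know are these.

- **Free fermions.** At $r=1$ the model is a dimer model. The GFF limit is due to Kenyon [K1, K3], and uniqueness to Sheffield [S].
- **Weak interaction.** Giuliani, Mastropietro and Toninelli [GMT] proved the GFF limit for sufficiently small perturbations of dimers, including tilted states.
- **Zero slope.** Duminil-Copin, Kozlowski, Lammers and Manolescu [DKLM] proved it for the untilted six-vertex model with $-1\le\Delta\le-\frac12$. This was extended to domains in [ADHLM].
- **Five-vertex model, $r\neq1$.** The surface tension $\sigma$ and limit shapes are known [dGKW, KP, LT]. Kenyon and Prause [KP, §2.1] conjectured that the torus measures converge to a unique ergodic Gibbs measure of the given slope.

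To my knowledge, no GFF limit was known for tilted liquid states of the five- or six-vertex model outside the perturbative regime.

### The new result

For $1<\theta<\min(\frac1{1-s},\frac1{1-t})$, the numbers
$$p_1=1-\theta(1-t),\quad p_2=\theta-1,\quad p_3=1-\theta(1-s),\quad p_4=\theta(1-s-t)$$
are positive and sum to 1. For $r>1$, the intermediate value theorem gives such a $\theta$ with
$$\sin\pi p_2\,\sin\pi p_4=(r^2-1)\sin\pi p_1\,\sin\pi p_3.\tag{2}$$
For example, $\theta=\frac3\pi\arccos\frac1{2r}$ when $s=t=\frac13$. Put $\alpha_1=1$, $\alpha_{j+1}=e^{2\pi \mathrm ip_j}\alpha_j$, and
$$\ell(x)=(\alpha_4-\alpha_2)x_1+(\alpha_3-\alpha_1)x_2+(\alpha_2-\alpha_3)\,u\cdot x .$$
The real-linear map $\ell:\mathbb R^2\to\mathbb C$ is invertible, by Lemma 4.

**Theorem 1.** Let $r>1$ and let $u$ be any non-extremal slope.

**(a)** There is exactly one ergodic Gibbs measure $\mu$ of slope $u$. It is the limit of the measures on the $N\times N$ torus with height changes $(\lfloor Ns\rfloor,\lfloor Nt\rfloor)$.

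**(b)** As $|x|\to\infty$,
$$\operatorname{Var}_\mu\big(h(x)-h(0)\big)=\frac{\log|\ell(x)|}{\pi^2\theta^2}+c(r,u)+o(1),$$
and $h(x)-h(0)$ is asymptotically normal.

**(c)** For $\phi\in C_c^\infty(\mathbb R^2)$ with $\int\phi=0$, the variable
$$\int\phi(y)\big(h(\lfloor Ny\rfloor)-u\cdot\lfloor Ny\rfloor\big)\,dy$$
converges in law to a centred Gaussian of variance
$$V_\phi=-\frac1{2\pi^2\theta^2}\iint\phi(y)\phi(y')\log|\ell(y-y')|\,dy\,dy'.$$

By linearity, (c) gives joint convergence for all test functions. Part (b) shows that $\theta$ is unique. The case $r<1$ is not treated here.

The coefficient is the one predicted from the surface tension. Our $\alpha_j$ are the images of $-1/(r^2-1),0,1,\infty$ under a Möbius map to the disc sending the conformal coordinate $w$ of [KP] to 0. Their Bethe ansatz formulas then give $\sqrt{\det\operatorname{Hess}\sigma}=\pi\theta^2$. The proof does not use this.

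### The idea

Burenev and Pronko [BP] found that the boxed five-vertex partition function is a single determinant, although the model is interacting. Its entries are contour integrals of products of powers of linear factors, singular at four points with cross-ratio $r^{-2}$. The number of paths, which is a height, enters the exponents alongside the two lattice dimensions.

A similar structure appears here locally, with the height as a third coordinate. Four-point integrals form the correlation kernel of domino shuffling (§2), and the five-vertex model is a level surface of that process (§3). Sections 4–6 transfer fluctuations from dimers to the level surface. Section 7 proves uniqueness by Sheffield's cluster-swapping method.

### Quoted results

**(Q1)** [CKP, KOS] Square-lattice dimers with weights $2\sin\pi p_j$ on the four edge types have an ergodic Gibbs measure with edge probabilities $p_j$. It is determinantal, and its kernel is the inverse Kasteleyn matrix tending to zero at infinity. This inverse is unique because the characteristic polynomial has finitely many zeros on the unit torus. The measure is tail trivial [S, Ch. 9].

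**(Q2)** [P, L] The boundary partition functions of a positively weighted planar bipartite graph in a disc, if not all zero, are the Plücker coordinates of a point of the totally nonnegative Grassmannian. Totally positive points are dense there. A totally positive matrix has positive eigenvalues (Gantmacher–Krein).

**(Q3)** [LT, dGKW] Let $\sigma(u)$ be the least specific free energy of a translation-invariant measure of mean slope $u$. For $r>1$ it is strictly convex on the non-extremal slopes. An $n$-box with boundary values within $o(n)$ of a plane of non-extremal slope $u$ has partition function $e^{-n^2\sigma(u)+o(n^2)}$. Hence an invariant Gibbs measure with almost sure slope $u$ has specific free energy $\sigma(u)$.

**(Q4)** (Lanford–Ruelle; see [R].) For a finite-range interaction on a subshift of finite type, every invariant measure minimising the specific free energy is Gibbs.

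Throughout, constants may depend on $r$ and $u$.

## 2. Domino shuffling and the four-point kernel

### Space-time

Identify $P=(x,n)\in\mathbb Z^2\times\mathbb Z$ with the zero-sum vector $(-x_2,\,n-x_1,\,x_2-n,\,x_1)\in\mathbb Z^4$. We call $n$ time. In the standard basis $\varepsilon_j$ of $\mathbb Z^4$,
$$\varepsilon_2-\varepsilon_1=(e_2,1),\quad \varepsilon_3-\varepsilon_2=(0,-1),\quad \varepsilon_4-\varepsilon_3=(e_1,1),\quad \varepsilon_4-\varepsilon_1=(\mathbf 1,1).$$
Put $Z(v)=\sum v_j\alpha_j$ and $\alpha^v=\prod\alpha_j^{v_j}$. Then $\ell(x)=Z(x,u\cdot x)$.

We consider integer functions $H$, modulo constants, with $H(P+\varepsilon_j-\varepsilon_i)-H(P)\in\{0,1\}$ for $i<j$. For $F=n-H$ this is equivalent to
$$F(x,n+1)-F(x,n)\in\{1,2\},\qquad F(x+e,n+1)-F(x,n)\in\{0,1\}\tag{3}$$
for $e\in\{e_1,e_2,\mathbf 1\}$. The slices $F_n=F(\cdot,n)$ have increments $0$ or $-1$ in the directions $e_1,e_2$.

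A vector is *time-like* if its four coordinates strictly alternate in sign. Equivalently, $x_1$ and $x_2$ both lie strictly between $0$ and $n$. All other vectors are *space-like*. In particular, $(0,n)$ and all vectors with $|n|\le|x|_\infty$ are space-like.

Let $\operatorname{pr}(x,n)=(x_1+x_2-n,\,x_1-x_2)$. A vector $P$ is space-like exactly when $|n|\le|\operatorname{pr}P|_1$.

### Surfaces and dimers

A *surface* is a set $S\subset\mathbb Z^3$ that $\operatorname{pr}$ maps bijectively to $\mathbb Z^2$, with times differing by 1 over adjacent sites. We also require that $S$ lie above some flat surface $S_m=\{n\in\{m,m+1\}\}$ and agree with it outside a finite set.

A surface arises from $S_m$ by finitely many *flips*, each replacing a local minimum $P$ by $P+(\mathbf 1,2)$. Differences of points of a surface are space-like. Conversely, any finite set with space-like differences lies in a surface, by Lipschitz extension.

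For $b,w\in\mathbb Z^4$ with coordinate sums $-1$ and $+1$ respectively, put
$$I(b)=\{i:b+\varepsilon_i\in S\},\qquad I(w)=\{i:w-\varepsilon_i\in S\}.$$
When $|I|\ge3$, these points of $S$ form a black tile $b$ or a white tile $w$. The projected tiles tile the plane: a unit square with alternating times is one tile, and every other unit square splits into two triangles along its equal-time diagonal.

Let $\Gamma_S$ be the adjacency graph of tiles, which is the graph of Speyer [Sp]. It is bipartite. Adjacent tiles satisfy $w=b+\varepsilon_i+\varepsilon_j$, where $j$ is the cyclic successor of $i$ in both $I(b)$ and $I(w)$. For this edge $e$, of *type* $ij$, set
$$K(w,b)=K_{ij}=\alpha_i-\alpha_j,\qquad \chi_e=H(b+\varepsilon_j)-H(b+\varepsilon_i)+1_{j<i}.$$
The $\chi_e\in\{0,1\}$ sum to 1 around each tile. So $H|_S$ is the height function of a perfect matching of $\Gamma_S$. By (2),
$$-\frac{K_{23}K_{41}}{K_{12}K_{34}}=r^2-1=\frac{A^2}{B^2},\qquad\text{where } A=\sqrt{1-r^{-2}},\quad B=r^{-1}.\tag{4}$$

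### The dynamics

The graph $\Gamma_{S_0}$ is the square lattice, and $K$ is a Kasteleyn matrix for it by (4). Sample $(F_0,F_1)$ from the measure in (Q1). Gauge-equivalent weights are $A$ for types $23,41$ and $B$ for types $12,34$.

Write $(a,b,c,d)$ for the values of $F_n$ at $x,\ x+e_1,\ x+e_2,\ x+\mathbf 1$. Let the $\xi$'s be independent Bernoulli$(A^2)$ coins, one for each site being computed. Consider the rules
$$F_{n+1}(x+\mathbf 1)=\max(a,d+1)+\xi\,1\{a=b=c=d+1\},\tag{5}$$
$$F_{n-1}(x)=\min(a-1,d)-\xi\,1\{b=c=d=a-1\}.\tag{6}$$

Listing the solutions of (3) shows that (5) is the conditional law of $F_1$ given $F_0$, and (6) is that of $F_0$ given $F_1$. Summing over $F_1$ shows that $F_0$ is Gibbs with the following weights per square, with values listed up to a constant:
$$\begin{array}{c|c|c}
(0,0,0,0),\ (2,1,1,0)&(1,1,0,0),\ (1,0,1,0)&(1,0,0,0),\ (1,1,1,0)\\\hline A&B&1\end{array}\tag{7}$$
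For the last pattern the weight is $A^2+B^2=1$.

Define $F_2,F_3,\dots$ by (5). This is domino shuffling [EKLP]. Its stationarity is known [CT], as are space-like determinantal formulas for related dynamics [BF]. We prove the version we need, using Kenyon's form of the inverse Kasteleyn matrix [K2].

### The kernel

For tiles $b,w$ of $S$, call an index $k$ *admissible* if $(b-w)_k>0$, or if $(b-w)_k=0$ and $k\in I(b)\cup I(w)$. Such a $k$ exists, because $b-w$ has sum $-2$ and $|I(b)|\geq3$. Define
$$G(b,w)=\frac1{2\pi\mathrm i}\int_0^{\alpha_k\infty}\prod_{j=1}^4(z-\alpha_j)^{(b-w)_j}\,dz,\tag{8}$$
integrating along the ray through $\alpha_k$.

This does not depend on the admissible $k$. The integrand is $O(z^{-2})$, so two rays could give different values only if their indices were $k,k+2$ and the other two points were poles. We could then choose $m\in I(b)$ and $m'\in I(w)$ from $\{k,k+2\}$ so that $(b+\varepsilon_m)-(w-\varepsilon_{m'})$ is positive at both $k$ and $k+2$. That would be a time-like difference of points of $S$.

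**Proposition 2.** The gradient of $F$ extends to a $\mathbb Z^3$-stationary field. For distinct edges $e_a=w_ab_a$ of any $\Gamma_S$,
$$\mathbb E\prod_{a=1}^m\chi_{e_a}=\det\big[K(w_a,b_a)\,G(b_a,w_{a'})\big]_{a,a'=1}^m.\tag{9}$$

*Proof.* **Step 1: $KG=GK=\mathrm{Id}$.** For $w\ne w'$, choose $k$ with $(w-w')_k>0$. This $k$ is admissible for $(b,w')$ for every neighbour $b$ of $w$. The sum of
$$\frac{\alpha_i-\alpha_j}{(z-\alpha_i)(z-\alpha_j)}=\frac1{z-\alpha_i}-\frac1{z-\alpha_j}$$
around $w$ vanishes, so $\sum_bK(w,b)G(b,w')=0$.

For $w'=w$, integrating the same expression shows that $K(w,b)G(b,w)$ is the length of the counterclockwise arc from $\alpha_i$ to $\alpha_j$, divided by $2\pi$. These numbers sum to 1. The proof for $GK$ is the same.

**Step 2: the flat surface.** By Lemma 4 below, which uses only (8), $G$ tends to zero at infinity. So (9) holds on $S_0$ by (Q1).

**Step 3: a flip.** Suppose (9) holds on $S$, and let $S'$ be obtained by flipping $P$ to $P'$. On a large finite patch of $\Gamma_{S'}$, the right side of (9) defines a complex measure $\rho$ of mass 1 by inclusion–exclusion. By Step 1 and row and column operations, $\rho$ annihilates every multiple of $\sum_{e\ni v}\chi_e-1$, for each vertex $v$ of the patch. So $\rho$ is supported on matchings.

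The gradient of $H$ on $S'\setminus\{P'\}=S\setminus\{P\}$ is determined by edges common to both graphs. On their endpoints the two kernels $G$ agree. Indeed, $I(b)$ changes by at most one element, so some index is admissible for both surfaces. Hence $\rho$ gives the true law to $H$ away from $P'$.

Given these values, either $H(P')$ is forced, or there are two choices related by rotating two dimers. In the second case the two determinants differ by a transposition of columns, so the ratio of the masses is (4). This is also the ratio in (5), whose coin is independent of $H|_S$. Thus (9) holds on $S'$.

**Step 4: stationarity.** Surfaces containing large parts of $S_1$ show that $(F_1,F_2)$ has the same gradient law as $(F_0,F_1)$. The Markov chain is therefore stationary and extends to all $n\in\mathbb Z$. Translation gives (9) on every surface. ∎

Given $F_0$, the future and past are independent and are generated by (5) and (6). The edge probabilities $p_j$ give
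$$\mathbb E\,[F(x,n)-F(0,0)]=\theta\,(n-u\cdot x).\tag{10}$$

## 3. The level surfaces are five-vertex models

For $k\in\mathbb Z$, put
$$h_k(x)=\min\{n:F(x,n)\ge k\}.$$
By (3) and the monotonicity of the slices, each $h_k$ is a five-vertex height function.

The measure $M=\mathbb E\sum_k\delta_{h_k}$ does not depend on the additive constant in $F$. It is invariant under translations and under $h\mapsto h+1$. Also
$$M(h(0)=0)=\mathbb E[F(0,0)-F(0,-1)]=\theta .$$
So there is a translation-invariant gradient probability measure $\mu$ such that, with $h(0)=0$ under $\mu$,
$$\mathbb E\sum_kf(h_k)=\theta\sum_{j\in\mathbb Z}\mathbb E_\mu f(h+j)\qquad\text{for all }f\ge0.\tag{11}$$

**Theorem 3.** The measure $\mu$ is Gibbs for (1).

*Proof.* Single-site changes connect all height functions with given values outside a finite set. It therefore suffices to check the conditional law at the origin.

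Let $\mathcal E$ be an event depending on $h$ away from 0, on which $h(e)=1$ and $h(-e)=0$ for $e\in\{e_1,e_2,\mathbf 1\}$. Up to a constant, this is the only situation in which $h(0)$ is not forced.

If $h_k\in\mathcal E$, then $F(\mathbf 1,1)\ge k>F(-\mathbf 1,-1)$ and $F_0(-e_i)\ge k>F_0(e_i)$. By (3), $F_0(-e_i)=k$ and $F_0(e_i)=k-1$. Normalise $F_0(-e_1)=1$. Then only $k=1$ contributes, and for $v\in\{0,1\}$,
$$M(\mathcal E,\ h(0)=1-v)=\mathbb P(h_1\in\mathcal E,\ F_0(0)=v).$$

The key observation is that two truncations evolve autonomously.

- The field $\min(F_{n+1},1)$ is a function of $\min(F_n,1)$ and the coins. In (5), either $a\ge1$ and the output is at least 1, or all four inputs are below 1.
- Likewise, by (6), $\max(F_{n-1},0)$ is a function of $\max(F_n,0)$ and the coins.

Let $\mathcal F$ be generated by $F_0$ away from the origin and by all coins except those at $\pm(\mathbf 1,1)$. Put
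$$E^+=\{F(\mathbf 1,1)\ge1\},\qquad E^-=\{F(-\mathbf 1,-1)\le0\}.$$
The value $F_0(0)$ affects $F_1$ only on $\{0,1\}^2$, and on $E^+$ we have $F_1\ge1$ there. The analogous statement holds for $F_{-1}$ on $E^-$. So on $E^+\cap E^-$, the function $h_1$ away from the origin agrees with an $\mathcal F$-measurable function. Hence
$$\{h_1\in\mathcal E\}=\mathcal E'\cap E^+\cap E^-$$
for some $\mathcal E'\in\mathcal F$ on which $F_0(-e_i)=1$ and $F_0(e_i)=0$.

On $\mathcal E'$, the probability $\mathbb P(F_0(0)=v,E^+,E^-\mid\mathcal F)$ is proportional to a product over the four squares at the origin. Each factor is the weight (7), multiplied where relevant by the probability of $E^\pm$:

| square | case | $v=0$ | $v=1$ |
|---|---|---|---|
| NE: $(v,0,0,d)$ | $d=0$ | $A$ | $1$ |
| NE | $d=-1$ | $A^2$ | $A$ |
| SW: $(a,1,1,v)$ | $a=1$ | $1$ | $A$ |
| SW | $a=2$ | $A$ | $A^2$ |

In every case, the product of the NE and SW factors does not depend on $v$. The other two squares contribute $B^{|v-F_0(y)|}$ for $y=\pm(e_1-e_2)$. Since $F_0(y)=1-h_1(y)$, these factors equal $r^{-|h_1(0)-h_1(y)|}$. They are exactly the factors of (1) involving $h(0)$. ∎

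Fix $x$, and put $D=h(x)-h(0)$ and $X_n=F(x,n)-F(0,0)$. Apply (11) to the indicators of $\{h(x)\le n,\ h(0)>0\}$ and $\{h(x)>n,\ h(0)\le0\}$. This gives $\mathbb EX_n^\pm=\theta\,\mathbb E_\mu(n-D)^\pm$. With (10),
$$\mathbb E_\mu D=u\cdot x,\qquad \mathbb E_\mu|D-n|=\theta^{-1}\,\mathbb E|X_n|.\tag{12}$$

## 4. Estimates for dimer heights

All estimates in this section are uniform in the surface.

**Lemma 4.** For space-like $P$ we have $|Z(P)|\ge c|P|$. The kernel $G$ is bounded, and for large $v=b-w$,
$$G(b,w)=\frac1{2\pi\mathrm i}\left(\frac1{Z(v)}+\frac{\alpha^v}{\overline{Z(v)}}\right)+O(|v|^{-2}).\tag{13}$$

*Proof.* As shown after (8), the signs of $v$ do not alternate. So a line separates the zeros of the integrand $f$ from its poles. That is, there are a unit complex number $\beta$, a real $c_1$ and $\delta>0$ such that $\operatorname{Re}(\bar\beta\alpha_j)$ is at least $c_1+\delta$ when $v_j>0$, and at most $c_1-\delta$ when $v_j<0$. There are finitely many sign patterns, so $\delta$ is uniform. This gives $\operatorname{Re}(\bar\beta Z(v))\ge\delta|v|_1-2$, and in the same way $|Z(P)|\ge\delta|P|_1$.

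Rotate the contour to the ray through $\beta$. Pairing zeros with poles gives $|f(y\beta)|\le Ce^{-c|v|y}$ for $0\le y\le1$. Near zero,
$$f(z)=\alpha^v\exp\big(-z\overline{Z(v)}+O(|v||z|^2)\big).$$
So the part $|z|\le1$ of the integral is $\alpha^v/\overline{Z(v)}+O(|v|^{-2})$. After $z\mapsto1/z$, the same argument gives $1/Z(v)+O(|v|^{-2})$ for the rest. ∎

Put $g(P)=\pi^{-2}\log|Z(P)|$, with $g(0)=0$. For paths $\gamma_a$ from $P_a$ to $Q_a$, let
$$\mathcal G(\gamma_1,\gamma_2)=\tfrac12\big[g(P_1-Q_2)+g(Q_1-P_2)-g(P_1-P_2)-g(Q_1-Q_2)\big].$$
This is additive under concatenation. We write $\kappa$ for joint cumulants. The next two lemmas follow the methods of [K1] and [GMT].

**Lemma 5.** Fix $m\ge2$ and $c>0$. Let $\gamma_1,\dots,\gamma_m$ be lattice paths in a surface, where $\gamma_a$ has at most $L_a$ steps and $L_a\ge1$. Suppose that $1+\operatorname{dist}(\gamma_a,\gamma_{a'})\ge c\max(L_a,L_{a'})$ for $a\ne a'$. Then
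$$\kappa\big(H(Q_1)-H(P_1),\dots,H(Q_m)-H(P_m)\big)=1_{m=2}\,\mathcal G(\gamma_1,\gamma_2)+O(1/L_{\max}).$$

*Proof.* Each height difference is a constant plus a signed sum of the $\chi_e$ along its path. By (9),
$$\kappa(\chi_{e_1},\dots,\chi_{e_m})=(-1)^{m-1}\sum_{m\text{-cycles }\tau}\ \prod_aK(w_a,b_a)G(b_a,w_{\tau a}).$$
If edges repeat, the same formula holds after subtracting 1 from the matrix entries with $a>a'$ and $e_a=e_{a'}$.

By Lemma 4, the sum over all edges of the absolute values of the $\tau$-terms is at most
$$C\prod_a\frac{L_a}{\max(L_a,L_{\tau a})}\le C\,\frac{L_{\min}}{L_{\max}}.\tag{14}$$
To see the inequality, follow the cycle from the smallest $L_a$ to the largest. The same bound holds for $\mathcal G$. This proves the lemma when $L_{\min}$ is bounded. Otherwise we may discard any error smaller than (14) by a factor $O(1/L_{\min})$.

Insert (13) and expand. Each edge receives one of the factors $K$, $K\alpha^{b-w}$, $K\alpha^b$, $K\alpha^{-w}$. These are the increments, from $b+\varepsilon_i$ to $b+\varepsilon_j$, of the functions $-Z(P)$, $\overline{Z(P)}$, $-\alpha^P$, $\alpha^{-P}$ respectively.

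In a product that uses both terms of (13), some edge receives one of the last two factors. Since $|\alpha^P|=1$, summation by parts along its path gains a factor $O(1/L_a)$. Such products can be discarded.

The remaining products are Riemann sums for
$$2\operatorname{Re}\ (-1)^{m-1}\int_{Z(\gamma_1)}\!\cdots\int_{Z(\gamma_m)}\sum_\tau\prod_a\frac{-dz_a}{2\pi\mathrm i\,(z_a-z_{\tau a})}.$$
For $m=2$ this equals $\mathcal G$. For $m\ge3$ the sum over cycles vanishes, since as a function of $z_1$ it decays and its residues cancel. ∎

**Lemma 6.** Let $P$ be space-like, $X=H(P)-H(0)$ and $W(P)=\operatorname{Var}X$. Then $W(P)=g(P)+O(1)$, and $\kappa_m(X)=O_m(1)$ for $m\ge3$. Consequently
$$\|X-\mathbb EX\|_p\le C_p\sqrt{\log(2+|P|)}.\tag{15}$$
Moreover, there is a constant $c_0$ such that $W(P)=g(P)+c_0+O(1/|P|)$ on the cone $|n|\le|x|_\infty$.

*Proof.* Take a surface through $0$ and $P$. Join these points by $m$ paths whose projections follow circular arcs meeting at fixed distinct angles. Cut each path dyadically from both ends, into $O(1)$ pieces of length $O(2^j)$ for each $j$.

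Lemma 5 applies to every choice of one piece per path. The errors sum to $O(\sum_j(j+1)^{m-1}2^{-j})=O(1)$. For $m=2$ the main terms sum to $g(P)$.

For the last claim, stationarity gives
$$W(P+a)-W(P)=\operatorname{Cov}\big(H(a)-H(0),\ H(P+a)-H(-P)\big).$$
Suppose that $a$, $P$, $P+a$ and $2P+a$ are space-like and that $|a|/|P|$ is below a small constant. The four points then lie in a surface. Apply Lemma 5 with $L_1=L_2=C|P|$, routing the second path around the first. The main term is $g(P+a)-g(P)$, so $W-g$ changes by $O(1/|P|)$ from $P$ to $P+a$.

Boundedly many such steps join a point $(x,n)$ of the cone to $(x,0)$. Boundedly many join $(x,0)$ to any $(x',0)$ with $|x|\le|x'|\le2|x|$. Summing over dyadic scales proves the claim. ∎

**Lemma 7.** Up to an additive constant, the variable $X$ of Lemma 6 has the law of a sum of independent Bernoulli variables.

*Proof.* We must show that the generating polynomial of $X$ has only real zeros. Take a surface through $0$ and $P$, and a simple path joining them. Condition on all edges outside a large box. Taking absolute values in (9) shows that the conditional law is a finite planar dimer measure with weights $|K|$. By tail triviality and Hurwitz's theorem, it suffices to treat this finite model.

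Up to a constant, $X=\sum\pm\chi_e$ over the $k$ edges crossed by the path, with the sign determined by which side the black endpoint is on. Subdivide each edge with a minus sign into three, and let the path cross the middle part, whose indicator is $1-\chi_e$. Now all signs are plus, and all black endpoints are on the same side.

Cut the sphere along the path. This gives a graph in a disc with boundary half-edges in the order $1,\dots,k,k',\dots,1'$. Let $\mathcal Z_{I,J}$ be the weight of the matchings using exactly the half-edges in $I$ and $J'$. The generating polynomial is proportional to $\sum_Iy^{|I|}\mathcal Z_{I,I}$.

By (Q2), the $\mathcal Z_{I,J}$ are the Plücker coordinates, indexed by $(\{1,\dots,k\}\setminus I)\cup J'$, of a totally nonnegative point. At a totally positive point, $\mathcal Z_{I,J}/\mathcal Z_{\emptyset,\emptyset}=\det U_{I,J}$ for a totally positive matrix $U$. The polynomial is then proportional to $\det(1+yU)$, which has real zeros. Density finishes the proof. ∎

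## 5. Proof of Theorem 1(b)

In §§5–6, $\mu$ is the measure defined by (11). Put
$$\bar h=u\cdot x,\qquad m_n=\mathbb EX_n=\theta(n-\bar h),\qquad\lambda^2=\pi^{-2}\log|\ell(x)|+c_0 .$$
Call $n$ *central* if $|n-\bar h|\le\lambda^{3/2}$. Since $s+t<1$, Lemma 6 gives $\operatorname{Var}X_n=\lambda^2+O(|x|^{-1/2})$ for central $n$ and large $x$.

A Bernoulli sum of variance $W$ has characteristic function bounded by $e^{-W(1-\cos y)}$. Near $y=0$, the fourth-order Taylor expansion of its logarithm has remainder $O(W|y|^5)$. The third and fourth cumulants of $X_n$ are bounded. So, for central $n$ and $|y|\le\pi$,
$$\big|\mathbb Ee^{\mathrm iyX_n}-e^{\mathrm iym_n-\lambda^2y^2/2}\big|\le C\big(|x|^{-1/2}y^2+|y|^3+\lambda^2|y|^5\big)e^{-c\lambda^2y^2}.$$

For integer $k$ and real $z$,
$$|k|=\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\cos ky}{1-\cos y}\,dy,\qquad |z|=\frac1{\pi}\int_{\mathbb R}\frac{1-\cos zy}{y^2}\,dy.$$
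The function $\frac1{1-\cos y}-\frac2{y^2}$ equals $\frac16+O(y^2)$, and its integral over $[-\pi,\pi]$ equals $\int_{|y|>\pi}2y^{-2}dy$. Therefore, for central $n$,
$$\mathbb E|X_n|=\mathbb E|m_n+\lambda\mathcal N|-\tfrac16\varphi_\lambda(m_n)+O(\lambda^{-2}),\tag{16}$$
where $\mathcal N$ is standard normal and $\varphi_\lambda$ is the density of $\lambda\mathcal N$.

By (12) and (16), $\mathbb E_\mu|\theta(D-\bar h)/\lambda-z|\to\mathbb E|\mathcal N-z|$ for each real $z$. These functions of $z$ are convex, so their derivatives converge. This proves asymptotic normality.

For the variance, let $\psi(z)=\{z\}(1-\{z\})$, where $\{z\}$ is the fractional part. Every square-integrable $U$ with mean $\bar h$ satisfies
$$\sum_{n\in\mathbb Z}\big(\mathbb E|U-n|-|\bar h-n|\big)=\operatorname{Var}U+\mathbb E\psi(U)-\psi(\bar h).\tag{17}$$
Indeed, $\sum_{|n|\le R}|z-n|=R(R+1)+z^2+\psi(z)$ for $|z|\le R$. We apply (17) to $U=D$ and to $U=\bar h+\lambda\mathcal N/\theta$.

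Non-central terms contribute $o(1)$ to both sums. This is clear for the Gaussian. For $D$, the terms with $|n|\ge|x|_\infty$ vanish because $|D|\le|x|_\infty$. By (12) and (15), each other non-central term is at most
$$C\,\mathbb E|X_n-m_n|^8/|m_n|^7\le C\lambda^8/|m_n|^7,$$
and these bounds sum to $O(\lambda^{-1})$.

Over central $n$, the errors in (16) sum to $O(\lambda^{-1/2})$, and $\sum_n\varphi_\lambda(m_n)\to1/\theta$. Also $\psi(D)=0$ and $\mathbb E\psi(\bar h+\lambda\mathcal N/\theta)\to\frac16$. Subtracting the two instances of (17) gives
$$\operatorname{Var}_\mu D=\frac{\lambda^2}{\theta^2}+\frac16\Big(1-\frac1{\theta^2}\Big)+o(1).\qquad∎$$

## 6. Proof of Theorem 1(c)

We show that the average of many level surfaces is close to a dimer height field. A single level surface has the same limiting variance as this average, which forces it to be close to the average.

Let $c_x$ be the integral of $\phi$ over $(x+[0,1)^2)/N$. Then $\sum c_x=0$, $c_x=O(N^{-2})$, and $c_x=0$ unless $|x|\le CN$. The variable in (c) is
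$$Y(h)=\sum_x c_x\big(h(x)-u\cdot x\big).$$
By (b),
$$\mathbb E_\mu Y^2=-\tfrac12\sum_{x,y}c_xc_y\operatorname{Var}_\mu\big(h(x)-h(y)\big)\longrightarrow V_\phi.\tag{18}$$

Put $n_x=\lfloor u\cdot x\rfloor$ and $P_x=(x,n_x)$. All differences $P_x-P_y$ lie in the cone of Lemma 6. Normalise $F(0,0)=0$ and define
$$Y_j^*=-\theta^{-1}\sum_xc_x\big(F(x,n_x+j)-\mathbb EF(x,n_x+j)\big).$$

**Step 1: $Y_0^*$ converges, with all moments, to a centred Gaussian of variance $V_\phi$.**

The variance converges by Lemma 6, as in (18). Fix $m\ge3$. Choose base points $o_1,\dots,o_m$ at distances of order $N$ from each other and from the support of $(c_x)$. Then
$$\kappa_m(Y_0^*)=\theta^{-m}\sum_{x_1,\dots,x_m}c_{x_1}\cdots c_{x_m}\,\kappa\big(H(P_{x_1})-H(P_{o_1}),\dots,H(P_{x_m})-H(P_{o_m})\big).$$
All points here lie in one surface.

Let $L=N^{1-1/(2m)}$. Tuples with two of the $x_a$ within distance $L$ have total weight $O(N^{-1/m})$. By (15), they contribute $o(1)$.

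For any other tuple, join $P_{o_a}$ to $P_{x_a}$ by paths of length $O(N)$ at mutual distance at least $c_mL$. Such paths can be drawn one at a time on successively finer grids, going around the earlier ones. Cut them into pieces of at most $L$ steps. Lemma 5 bounds the cumulant by $O((N/L)^m/L)=o(1)$.

**Step 2: $\|Y_j^*-Y_0^*\|_2\le Cj\sqrt{\log N}/N$ for $j\geq0$.**

Up to a constant, $F(x,n_x+1)-F(x,n_x)$ is a dimer indicator. For large $|x-y|$, the indicators at $x$ and $y$ belong to a common surface. By (9) and (13), their covariance is $O(|x-y|^{-2})$. So $\operatorname{Var}(Y_1^*-Y_0^*)=O(N^{-2}\log N)$, and stationarity gives the claim.

**Step 3: averaging over levels.**

Let $T=\lfloor\sqrt N\rfloor$ and $J=F(0,T)$. The levels $k=1,\dots,J$ are exactly those with $1\le h_k(0)\le T$. By (11),
$$\mathbb E\sum_{k=1}^J\Psi(Y(h_k))=\theta T\,\mathbb E_\mu\Psi(Y)\tag{19}$$
for every function $\Psi$. By (15), $\|J-\theta T\|_2=O(\sqrt{\log N})$.

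Fix $x$ and write $f_j=F(x,n_x+j)$. This is a strictly increasing integer sequence, and
$$h_k(x)-n_x=1+\#\{j\ge1:f_j<k\}-\#\{j\le0:f_j\ge k\}.$$
Summing over $k$ gives
$$\sum_{k=1}^J\big(h_k(x)-n_x\big)=J+\sum_{j=1}^T(J-f_j)+R_x,\tag{20}$$
where
$$|R_x|\le\sum_{j\le0}f_j^++\sum_{j\ge1}f_j^-+\sum_{j\le T}(f_j-J)^++\sum_{j>T}(f_j-J)^-\le f_0^2+(f_T-J)^2 .$$
Both $f_0$ and $f_T-J$ have the law of $F(P_x)-F(0,0)$, whose mean is bounded. So $\|R_x\|_2=O(\log N)$ by (15).

Multiply (20) by $c_x$ and sum over $x$. With $\beta=\sum c_x(n_x-u\cdot x)=O(1)$, we get
$$\sum_{k=1}^JY(h_k)=\theta\sum_{j=1}^TY_j^*+(J-\theta T)\beta+\sum_xc_xR_x .$$
By Step 2, the right side is $\theta TY_0^*+o(T)$ in $L^2$.

**Step 4: removing the average.**

Use (18), (19) and Steps 1 and 3:
$$\mathbb E\sum_{k=1}^J\big(Y(h_k)-Y_0^*\big)^2=\theta T\,\mathbb E_\mu Y^2-2\,\mathbb E\Big[Y_0^*\sum_{k=1}^JY(h_k)\Big]+\mathbb E\big[J(Y_0^*)^2\big].$$
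The right side is $\theta T(V_\phi-2V_\phi+V_\phi)+o(T)=o(T)$. For bounded Lipschitz $\Psi$, (19) and Cauchy–Schwarz now give
$$\mathbb E_\mu\Psi(Y)=\mathbb E\Big[\frac J{\theta T}\,\Psi(Y_0^*)\Big]+o(1)=\mathbb E\Psi(Y_0^*)+o(1).$$
Step 1 completes the proof. ∎

## 7. Proof of Theorem 1(a)

This section adapts the cluster-swapping argument of [S, Ch. 8] to the diagonal interaction (1).

By (12) and (b), $\mu$ has almost sure slope $u$. Let $\nu$ be any invariant Gibbs measure with almost sure slope $u$. We show that $\nu=\mu$. Applied to the ergodic components of $\mu$, this also shows that $\mu$ is ergodic.

Sample $(h,h')$ from $\mu\otimes\nu$ and put $f=h-h'$.

**No level of $f$ can be singled out.** Suppose that, on an invariant event of positive probability, a translation-invariant rule selects a level $c(f)$ with $c(f+1)=c(f)+1$. Then $f-c(f)$ is stationary on that event. So, for large $C$, the probability that $|f(x)-f(0)|\le C$ is bounded below uniformly in $x$. This contradicts (b) and the independence of $h$ and $h'$.

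**Lines and clusters.** Triangulate $\mathbb Z^2$ with the diagonals $\{x,x+\mathbf 1\}$. Along each edge, $f$ changes by at most 1. Its half-integer level lines are therefore disjoint loops and bi-infinite paths in the dual hexagonal lattice. To *reverse* a line, exchange $\nabla h$ and $\nabla h'$ on the edges it crosses. This gives another pair of height functions.

Call a unit square a *contact* if both its triangles are visited by lines but its diagonal is not crossed. At any other square, reversals fix or exchange the two local configurations, so the product of their weights is unchanged.

At a contact, this product is 1 if $f(x+e_1)=f(x+e_2)$, and $r^{-2}$ otherwise. In the first case, join the two lines by a *bond* across the diagonal with probability $1-r^{-2}$, independently. Call the resulting law $\mathbf P$. It is Gibbs for local weights in which a bond has weight $1-r^{-2}$ and every unbonded contact has weight $r^{-2}$.

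A *cluster* is a maximal family of lines connected by bonds. All its lines have the same level. Reversing a whole cluster preserves every local weight. Let $\widetilde{\mathbf P}$ be obtained from $\mathbf P$ by reversing each cluster independently with probability $\frac12$.

**The measure $\widetilde{\mathbf P}$ is Gibbs, and both its heights have almost sure slope $u$.** Let $\eta$ be a subgradient of $\sigma$ at $u$. On invariant laws of pairs with bonds, consider the specific free energy minus $\eta\cdot(\text{mean slope of }h+h')$. By subadditivity of entropy and (Q3), its minimum is $2(\sigma(u)-\eta\cdot u)$, and $\mathbf P$ attains it.

Random reversal preserves the energy, the bonds and $\nabla(h+h')$. It does not lower the specific entropy, because clusters inside an $n$-box receive independent uniform orientations and only $O(n)$ clusters meet its boundary. So $\widetilde{\mathbf P}$ is also a minimiser, and it is Gibbs by (Q4). Its ergodic components are minimisers too, so strict convexity forces both slopes to be $u$.

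**There are no bi-infinite lines.** Suppose first that, with positive probability, some fixed box $\Lambda$ meets four of them.

The function $f\bmod2$ can be obtained from $f$ by reversing clusters, and only finitely many clusters meet $\Lambda$. So, with positive $\widetilde{\mathbf P}$-probability, $\Lambda$ meets four bi-infinite lines and $f$, suitably normalised, takes only the values 0 and 1 there. The four lines cut the plane into five regions. Each region contains an infinite component of $\{f\ge1\}$ or of $\{f\le0\}$ meeting $\Lambda$. By symmetry, with positive probability three distinct infinite components of $\{f\ge1\}$ meet $\Lambda$.

Now replace $h$ by the height function
$$x\mapsto\max\Big(h(x),\ \max_{y\in\Lambda}\big[h(y)+1+\min(x_1-y_1,\,x_2-y_2,\,0)\big]\Big).$$
Since $u$ is non-extremal, this raises $h$ at only finitely many sites. It also merges the three components. By the Gibbs property, with positive probability some superlevel set of $f$ has a component with at least three ends.

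Hence, for some $R$, a positive density of sites $x$ have the following property. For some $c$, there is a connected set of diameter at most $R$, containing $x$ and contained in $\{f\ge c\}$, whose removal splits its component into at least three infinite parts.

For each $c$, the Burton–Keane count [BK] allows only $O(n)$ such sites in an $n$-box. Only values of $c$ within $O(R)$ of the range of $f$ on the box can occur. There are $o(n)$ of these, because $f$ has slope zero. This contradicts positive density.

So there are at most three bi-infinite lines. If there were any, the highest would single out a level. Hence there are none.

**All clusters are finite.** Suppose only finitely many loops surround each site. Then $f$ is constant on the sites surrounded by no loop, which singles out a level. So every finite set is surrounded by infinitely many loops.

An infinite cluster contains every loop surrounding one of its points. There can thus be at most one infinite cluster, and it would single out a level. Hence all clusters are finite.

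**Conclusion.** By the Gibbs property, given $\nabla(h+h')$ and the bonds, the finite clusters have independent uniform orientations. So $\mathbf P$ is invariant under reversing all clusters, which exchanges $h$ and $h'$. Thus $\mu=\nu$.

Finally, consider the torus measures. Fixing planar values along two seams and using (Q3) bounds their partition functions below by $e^{-N^2\sigma(u)-o(N^2)}$. By subadditivity of entropy, each subsequential limit has mean slope $u$ and specific free energy at most $\sigma(u)$. By (Q3) and (Q4), it is Gibbs with almost sure slope $u$, so it equals $\mu$. ∎
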